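\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{hyp}{Hypothesis H}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\bxi}{\boldsymbol\xi}

\begin{document}

\title{Sums of Cantor sets in two bases: Diophantine dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_3$ and $K_4$ consist of the numbers in $[0,1]$ with digits $0$ and $1$ in base $3$ and in base $4$, respectively. We prove that $K_3+tK_4$ contains an interval, and that its natural measure has a H\"older continuous density, for every $t$ satisfying an explicit Diophantine condition. The excluded $t$ form a set of Hausdorff dimension zero.

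The same holds for any two multiplicatively independent bases whose digit sets satisfy a one-digit entropy inequality. For pseudorandom digit sets in large bases, this inequality asks for essentially no more than that the dimensions add up to more than $1$.

Finally, assuming an unproved lower bound for sums of few powers of $3$ and $4$, we show that infinitely many integers have only the digits $0$ and $1$ in both bases.
\end{abstract}

\maketitle

\part{The results and the plan of the proof}

\section{Introduction}

Does the sum of two Cantor sets contain an interval as soon as their dimensions add up to more than $1$? The question goes back to Palis. Newhouse \cite{New} had obtained intervals when the product of the thicknesses exceeds $1$, and Moreira and Yoccoz \cite{MY} reached the dimension threshold for generic dynamically defined Cantor sets. Their proof perturbs the sets, so it is not available for sets defined by digits.

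For such sets the natural parameter is a dilation. Given a base $g$ and a set $\CD\subset\{0,\dots,g-1\}$, let $X(g,\CD)=\sum_{n\ge1}a_ng^{-n}$, with the $a_n$ independent and uniform in $\CD$, and let $K(g,\CD)$ be its support. The standard test case is
\[
K_3=K(3,\{0,1\}),\qquad K_4=K(4,\{0,1\}).
\]
The dimensions add up to $1.13\ldots$, whereas the product of the thicknesses is $1/2$. Let $\nu_t$ be the law of $X(3,\{0,1\})+tX(4,\{0,1\})$, the summands being independent. Nazarov, Peres and Shmerkin \cite{NPS} found that $\nu_t$ is singular for a dense $G_\delta$ set of $t$. On the other hand, by work of Shmerkin and Solomyak \cite{Sh14,SS,Sh19}, outside a set of $t$ of dimension zero it has a density lying in $L^q$ for every finite $q$.

Bounds in $L^q$ do not produce intervals, because they say nothing about an individual point. The projection theorem of Peres and Schlag \cite{PS} gives continuity only above dimension $2$. Yu \cite{Yu} obtained continuous densities for almost every dilation when the bases are large and the Fourier transforms have small $L^1$ norm. For recent work on related regularity questions, see \cite{ARW,KK}.

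The aim of this paper is to prove continuity for individual dilations, including cases close to the dimension threshold. In the test case, our result reads as follows.

\begin{thm}\label{thm:34}
For all $t$ outside a set of Hausdorff dimension zero, $\nu_t$ has a H\"older continuous density. In particular, $K_3+tK_4$ contains an interval.
\end{thm}

By \cite{NPS}, the exceptional set is uncountable. It can be described explicitly. For $k\in\Z$, let $\|k\|_g$ be the least number of terms needed to write $k$ as a sum of numbers $\pm g^n$ with $n\ge0$. Given bases $g_1,g_2$, we call $t\ne0$ \emph{Diophantine} if there is a $C$ such that, for every $\theta>0$,
\begin{equation}\label{eq:dioph}
1+|tk_1-k_2|\ge |k_1|^{1-\theta}\exp\big(-C\|k_1\|_{g_1}-C\|k_2\|_{g_2}\big)
\end{equation}
for all integers $k_1,k_2$ with $|k_1|$ sufficiently large.

The digit sets enter through a single number. For a random variable $Z$ in $\Z/g\Z$, put $\Delta(Z)=\log g-H(Z)$, where $H$ is Shannon entropy. Let $\eta(g,\CD)$ be the least $\eta$ such that
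\begin{equation}\label{eq:eta}
\Delta(Z+a)\le\eta\,\Delta(Z)
\end{equation}
for all $Z$, where $a$ is uniform in $\CD$ and independent of $Z$. This is the strong data processing constant of Ahlswede and G\'acs \cite{AG}. Taking $Z$ constant shows that $\eta(g,\CD)\ge1-\dim K(g,\CD)$.

\begin{thm}\label{thm:general}
Let $g_1,g_2$ be multiplicatively independent bases, and let $\CD_1,\CD_2$ be digit sets with $\gcd(\CD_i-\CD_i)=1$. Put $\eta_i=\eta(g_i,\CD_i)$, number the bases so that $\eta_1\le\eta_2$, and assume that
\begin{equation}\label{eq:cond}
\eta_1+\eta_2<1.
\end{equation}
Then the law $\nu_t$ of $X(g_1,\CD_1)+tX(g_2,\CD_2)$ has a H\"older continuous density for every Diophantine $t$. The numbers that are not Diophantine form a set of Hausdorff dimension zero.
\end{thm}

For most digit sets, \eqref{eq:cond} is close to the necessary condition on the dimensions.

\begin{cor}\label{cor:random}
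Let $\eps>0$, and let $g_1,g_2$ be multiplicatively independent and large in terms of $\eps$. Assume that $\gcd(\CD_i-\CD_i)=1$, that
\[
\Big|\sum_{a\in\CD_i}e(aj/g_i)\Big|^2\le g_i^{\eps}\,\#\CD_i\qquad(0<j<g_i),
\]
and that the two dimensions add up to at least $1+3\eps$. Then the conclusion of Theorem~\ref{thm:general} holds.
\end{cor}

By Hoeffding's inequality, a random digit set of given size satisfies this exponential sum bound with probability tending to $1$.

One reason to care about individual dilations is arithmetic. Are there infinitely many integers with only the digits $0$ and $1$ in both base $3$ and base $4$? This problem was studied by Burrell and Yu \cite{BY}. It lies outside the range of the two-base theorem of Erd\H os, Graham, Ruzsa and Straus \cite{EGRS}, and it is a case of a conjecture of Bloom and Croot \cite{BC}. Only the countably many dilations $4^b/3^a$ matter here, so a statement about almost every $t$ is of no use. We reduce the problem to the following assertion about coprime bases $g_1,g_2$.

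\begin{hyp}
There is a $C_0$ such that, for all $a,b\ge1$ and all integers $k_1,k_2$ with $0<|k_1|\le\frac78g_1^a$,
\[
\Big|\frac{k_1}{g_1^a}-\frac{k_2}{g_2^b}\Big|\ge\frac{|k_1|}{g_1^a}\,(a+1)^{-C_0}\exp\big(-C_0\|k_1\|_{g_1}-C_0\|k_2\|_{g_2}\big).
\]
\end{hyp}

When $k_1,k_2$ are single powers, this follows from Baker's theorem. In general it is what one expects from counting the possible $k_1,k_2$, but known bounds, such as those obtained by Stewart's method \cite{St}, are far weaker.

\begin{thm}\label{thm:integers}
In the setting of Theorem~\ref{thm:general}, let $g_1,g_2$ be coprime and let $0\in\CD_1\cap\CD_2$. Assume Hypothesis~H, and write $1+\gamma$ for the sum of the two dimensions. Then, for all $a$ in a set of positive lower density, there are $\gg g_1^{\gamma a}$ integers in $[0,g_1^a)$ whose digits in base $g_i$ lie in $\CD_i$ for $i=1,2$. This applies to the digits $\{0,1\}$ in bases $3$ and $4$.
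\end{thm}

\begin{rem}
Theorems~\ref{thm:34} and~\ref{thm:general} and Corollary~\ref{cor:random} are unconditional. Theorem~\ref{thm:integers} is not, so we do not settle the problem about integers. We also cannot decide whether $t=1$ is Diophantine, and we prove nothing for digit sets that violate \eqref{eq:cond}.
\end{rem}

\subsection*{Notation}
Logarithms are natural and $e(x)=e^{2\pi ix}$. We work with a constant $C\ge1$ and with $1/C\le|t|\le C$. Implied constants may depend on $C$, the bases and the digit sets. We say that $Y$ \emph{almost determines} $X$ if each value of $Y$ leaves $O(1)$ possible values of $X$. The recurring symbols are the following.

\medskip
\noindent
\begin{tabular}{@{}lp{0.76\textwidth}@{}}
$\alpha_i,\ \gamma$ & $\alpha_i=\log\#\CD_i/\log g_i$ and $\gamma=\alpha_1+\alpha_2-1$. By \eqref{eq:cond}, $\gamma>0$.\\
$\kappa_i$ & $\eta_i/(1-\eta_i)$. Thus $\kappa_1\le\kappa_2$, and \eqref{eq:cond} says that $\kappa_1\kappa_2<1$.\\
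$\Delta(X|Y)$ & $\log\#\mathcal X-H(X|Y)$, where $\mathcal X$ is the set of words, or the finite group, in which $X$ lives.\\
$\psi_L(x)$ & $e^L\psi(e^Lx)$.\\
$|A|$ & The Lebesgue measure of $A\subset\R$.
\end{tabular}

\section{Plan of the proof}\label{sec:plan}

\subsection{Slices at a typical depth}
We say that the $n$-th digit in base $g_i$ has \emph{depth} $n\log g_i$. A \emph{word} on an interval $J=(c,c']$ is a choice of digits $a_{i,n}\in\CD_i$ for all $(i,n)$ whose depth lies in $J$. There are $\asymp e^{(1+\gamma)|J|}$ words on $J$. Put
\[
\pi(a)=\sum_na_{1,n}g_1^{-n}+t\sum_na_{2,n}g_2^{-n},
\]
and let $\nu_J$ be the law of $\pi(a)$ for a uniformly random word on $J$. A \emph{slice} of $J$ is a set of the form $\{a:|\pi(a)-s|\le e^{-c'}\}$. If we fix the digits of depth at most $c_1$ and discard those of depth greater than $c_2$, then a slice of $J$ is mapped into $O(1)$ slices of $(c_1,c_2]$.

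The density of $\nu_t$ at the scale $e^{-L}$ is governed by the sizes of the slices of $(0,L]$. The first fact about them is the slicing theorem of Shmerkin \cite{Sh19} and Wu \cite{Wu}. In the next two propositions we assume only that the bases are multiplicatively independent and that $\gamma>0$.

\begin{prop}\label{prop:upper}
A slice of an interval of length $M$ has at most $e^{\gamma M+o(M)}$ elements, uniformly in the interval, in $s$ and in $t$.
\end{prop}

We need to know, in addition, that the elements of a nearly extremal slice look random at most depths.

\begin{prop}\label{prop:typical}
For all $m_0\ge1$ and $\eps>0$ there are $M_0$ and $\eps_0>0$ with the following property. Let $a$ be a random element of a slice of an interval $J$ of length $M\ge M_0$, with $H(a)\ge(\gamma-\eps_0)M$. Then, on average over the intervals $(c,c+m_0]\subset J$, the restriction of $a$ to $(c,c+m_0]$ is within $\eps$ of a uniform word in total variation.
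\end{prop}

\subsection{Slices at a prescribed depth}
The oscillation of $\nu_t$ at the scale $e^{-L}$ depends on the last digits, and Proposition~\ref{prop:typical} does not see them. To reach them, we use the following observation. A slice lies along a line. The digits at prescribed depths are read off from a point of a torus, around which this line winds. The entropy of that point can therefore be recovered from the position along the line, at certain other depths. At those depths, Proposition~\ref{prop:typical} shows that the position is obtained by adding fresh random digits to an offset. By \eqref{eq:eta}, a lack of entropy in the prescribed digits then forces a greater lack of entropy elsewhere. This cannot go on indefinitely.

We call $t$ \emph{$(C,\theta)$-good at depth $L$} if $1/C\le|t|\le C$ and
\begin{equation}\label{eq:good}
1+|tk_1-k_2|\ge|k_1|\exp\big(-C\|k_1\|_{g_1}-C\|k_2\|_{g_2}-\theta L\big)
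\quad\text{whenever } |k_1|\le\tfrac78e^L .
\end{equation}

\begin{prop}\label{prop:prescribed}
For all $C\ge1$ and $\tau>0$ there are $\lambda\in(0,1/2]$ and $\theta,\eps>0$ with the following property. Let $L$ be large, let $t$ be $(C,\theta)$-good at depth $L$, and let $\Omega$ be a set containing a proportion at most $e^{-\tau\lambda L}$ of the words on $(L-\lambda L,L]$. Then every slice of $(0,L]$ has at most $e^{(\gamma-\eps)L}$ elements that end with a word of $\Omega$.
\end{prop}

This is the main step of the paper, and it occupies Part~\ref{part:prescribed}.

\subsection{A mean square estimate}
Call $\psi$ a \emph{test function} if $\hat\psi$ is supported in $[-3/4,3/4]$, vanishes at $0$, and has $C^2$ norm at most $1$. Then $\psi(x)\ll(1+|x|)^{-2}$.

\begin{prop}\label{prop:L2}
For every $C$ there is a $\tau\in(0,1)$ with the following property. Let $L=N+l$ with $N\ge0$ and $l$ large, and let $t$ be $(C,\theta)$-good at depth $L$, where $\theta L\le l/4$. Then
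\[
\|\nu_{(N,L]}*\psi_L\|_2^2\le e^{N-2\tau l}
\]
for every test function $\psi$.
\end{prop}

\subsection{The main estimate}
Proposition~\ref{prop:prescribed} converts this mean square bound into a pointwise one.

\begin{thm}\label{thm:master}
Assume the hypotheses of Theorem~\ref{thm:general}. For every $C$ there are $\theta,\delta>0$ such that, if $L$ is large and $t$ is $(C,\theta)$-good at depth $L$, then
\[
\|\nu_{(0,L]}*\psi_L\|_\infty\le e^{-\delta L}
\]
for every test function $\psi$.
\end{thm}

\begin{proof}
Take $\tau$ from Proposition~\ref{prop:L2}, and then $\lambda,\theta,\eps$ from Proposition~\ref{prop:prescribed}. We may assume that $\theta\le\lambda/4$. Put $l=\lambda L$, $N=L-l$ and $F=\nu_{(N,L]}*\psi_L$. For every $s$,
\begin{equation}\label{eq:split}
|\nu_{(0,L]}*\psi_L(s)|\ll e^{-(1+\gamma)N}\sum_b|F(s-\pi(b))|,
\end{equation}
where $b$ runs over the words on $(0,N]$. Let $E=\{x:|F(x)|>e^{N-\tau l/4}\}$. Since $\hat F$ is supported in $[-e^L,e^L]$, we have
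\[
\sum_{j\in\Z}\ \sup_{j\le e^Lx\le j+1}|F(x)|^2\ll e^L\|F\|_2^2 .
\]
Hence $E$ is covered by $O(e^{l-3\tau l/2})$ intervals of length $e^{-L}$.

Consider first the $b$ with $s-\pi(b)\notin E$. Outside $E$ we have $F(x)\ll e^{N-\tau l/4}(1+e^N|x|)^{-2}$, by the decay of $\psi$. By Proposition~\ref{prop:upper}, these $b$ contribute at most $e^{-\tau l/4+o(L)}$ to \eqref{eq:split}.

For the remaining $b$, we expand $F$ as a sum over the words $b'$ on $(N,L]$, and we sort the pairs $(b,b')$ by the value of $j=\lfloor e^L(s-\pi(b)-\pi(b'))\rfloor$. The contribution is
\[
\ll e^{-\gamma L}\sum_{j\in\Z}\frac{n_j}{(1+|j|)^2},
\]
where $n_j$ is the number of pairs with a given $j$. These pairs lie in one slice of $(0,L]$, and $\pi(b')$ is within $e^{-L}$ of $E-je^{-L}$. By Proposition~\ref{prop:upper}, the proportion of words $b'$ with the latter property is at most $e^{-3\tau l/2+o(l)}$. So $n_j\le e^{(\gamma-\eps)L}$ by Proposition~\ref{prop:prescribed}, and the theorem follows.
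\end{proof}

\subsection{Logical order}
The statements depend on one another as follows:
\[
\begin{array}{c}
\text{Propositions \ref{prop:upper} and \ref{prop:typical}}\ \Longrightarrow\ \text{Propositions \ref{prop:prescribed} and \ref{prop:L2}}\\[2pt]
\Longrightarrow\ \text{Theorem \ref{thm:master}}\ \Longrightarrow\ \text{Theorems \ref{thm:34}--\ref{thm:integers}}.
\end{array}
\]
The last implication is carried out in \S\ref{sec:deduce}. Propositions~\ref{prop:upper} and~\ref{prop:typical} are proved in \S\ref{sec:typical}, Proposition~\ref{prop:L2} in \S\ref{sec:L2}, and Proposition~\ref{prop:prescribed} in \S\S\ref{sec:visible}--\ref{sec:iterate}.

\section{From Theorem~\ref{thm:master} to Theorems~\ref{thm:34}--\ref{thm:integers}}\label{sec:deduce}

We start with a covering lemma in the manner of Erd\H os and Kahane (see \cite{PSS}).

\begin{lem}\label{lem:cover}
Fix $\eps>0$ and a compact set $U\subset\R\setminus\{0\}$. If $C$ is large enough, then for every $\theta>0$ there are sets $S_r$, each a union of $O_\theta(e^{\eps r})$ intervals of length $e^{-r}$, with the following property. If $t\in U$ and \eqref{eq:good} fails for $k_1,k_2$ at depth $L$, then $t\in S_r$ for
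\[
r=\lfloor C\|k_1\|_{g_1}+C\|k_2\|_{g_2}+\theta L\rfloor .
\]
\end{lem}

\begin{proof}
We may assume that $r$ is large. We have $e^r\le|k_1|\le e^L$ and $|t-k_2/k_1|\le e^{-r}$. Choose $n_i\ge0$ with $g_i^{n_i}\le e^{-r}|k_1|<g_i^{n_i+1}$, and delete the terms smaller than $g_i^{n_i}$ from a shortest representation of $k_i$. What remains is $g_i^{n_i}k_i'$, where $|k_i'|\asymp e^r$ and $\|k_i'\|_{g_i}\le(r+1)/C$. Moreover,
\[
t=\frac{g_2^{n_2}k_2'}{g_1^{n_1}k_1'}+O(re^{-r}).
\]
Since $L\le(r+1)/\theta$, there are $O(r/\theta)$ choices of $(n_1,n_2)$. The integer $k_i'$ is determined by its residue modulo a power of $g_i$ of size $O(e^r)$, hence by at most $(r+1)/C$ signed powers out of $O(r)$. For large $C$, this leaves $O(e^{\eps r/3})$ choices of each $k_i'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
Let $t$ be Diophantine. Then there is a $C$ such that, for every $\theta>0$, the number $t$ is $(C,\theta)$-good at all large depths. Choose $\phi$ with $\hat\phi$ smooth, supported in $[-1/4,1/4]$ and equal to $1$ near $0$. The digits of depth greater than $L$ contribute $O(e^{-L})$ to the sum. Hence
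\[
\nu_t*(\phi_{L+1}-\phi_L)=\nu_{(0,L]}*\psi_L,
\]
where $\psi$ is a bounded multiple of a test function. By Theorem~\ref{thm:master}, this function is $O(e^{-\delta L})$, and by Bernstein's inequality its derivative is $O(e^{(1-\delta)L})$. Summing over integers $L$ shows that $\nu_t$ has a H\"older continuous density.

If $t\in U$ is not Diophantine, then for every large $C$ there is a rational $\theta>0$ such that $t\in S_r$ for infinitely many $r$. By Lemma~\ref{lem:cover}, such $t$ form a set of dimension at most $\eps$, for every $\eps>0$. \qed

\subsection{Proof of Theorem~\ref{thm:34}}
It is enough to show that $\eta(4,\{0,1\})\le1/2$ and $\eta(3,\{0,1\})\le2/5$.

Let $Z\in\Z/4\Z$. The indicators $Z'$ and $Z''$ of the events $Z\in\{0,1\}$ and $Z\in\{1,2\}$ determine $Z$. Writing out the law of $Z+a$ gives
\[
\Delta(Z+a)=\log2-\tfrac12H(Z')-\tfrac12H(Z'')\le\tfrac12\Delta(Z).
\]

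Now let $Z\in\Z/3\Z$. Put $y_j=3\,\mathbb P(Z+a=j)$ and $s_j=y_jy_{j+1}$. Then $\E\log s_Z=2\Delta(Z+a)$, so the Gibbs inequality yields
\[
\tfrac52\Delta(Z+a)\le\Delta(Z)+\log\Big(\tfrac13\sum_js_j^{5/4}\Big).
\]
It remains to check that $\sum s_j^{5/4}\le3$. Since $\sum y_j=3$, the number $q=\sum s_j$ is at most $3$, and $\sum s_j^2=q^2-6y_0y_1y_2$. Schur's inequality gives $3y_0y_1y_2\ge4q-9$. Using $s^{5/4}\le(3s+s^2)/4$, we obtain
\[
4\sum_js_j^{5/4}\le\min\{q^2+3q,\ q^2-5q+18\}.
\]
The first expression is less than $12$ for $q\le9/4$, and the second is at most $12$ for $2\le q\le3$. \qed

\subsection{Proof of Corollary~\ref{cor:random}}
Each dimension is at least $3\eps$. So it suffices to apply the next lemma with $Q=g_i^{\alpha_i-\eps}$.

\begin{lem}
Let $4\le Q\le g$, and assume that $|\E\,e(aj/g)|^2\le1/Q$ for $0<j<g$, where $a$ is uniform in $\CD$. Then
\[
\eta(g,\CD)\le1-\frac{\log Q}{\log g}+O\Big(\frac1{\log Q}\Big),
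\]
with an absolute implied constant.
\end{lem}

\begin{proof}
Let $\E$ now denote the mean over $\Z/g\Z$. Let $f\le g$ be the density of $Z$, and let $y=Tf$ be the density of $Z+a$. With $\Phi(x)=x\log x-x+1$, we must compare $\E\Phi(y)$ with $\E\Phi(f)$. Put
\[
r=\min\{(f-1)^2/Q,\ |f-1|\}\ll\Phi(f)/\log Q .
\]
For $M\ge1$, write $f-1=f_1+f_2$ with $f_2=(f-M)_+$. Then $\E f_1\le0$, and $v=T(f_1-\E f_1)$ satisfies $\E v^2\le\E f_1^2/Q$. We have
\[
\Phi(y)=\int_2^\infty(y-s)_+\frac{ds}s+O\big(\min\{(y-1)^2,|y-1|\}\big).
\]
Taking $M=Q$, we see that the error term has mean $\ll\E v^2+\E f_2\ll\E r$. Inside the integral we take $M=sQ$ and use $(y-s)_+\le Tf_2+v^2/(2s)$. The mean of the integral is thus at most
\[
\E\int_2^\infty\Big(\frac{(f-sQ)_+}s+\frac{\min\{|f-1|,sQ\}^2}{2Qs^2}\Big)ds\le\E f\log_+(f/Q)+O(\E r).
\]
Since $f\le g$, we have $f\log_+(f/Q)\le(1-\log Q/\log g)\Phi(f)+O(r)$, which finishes the proof.
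\end{proof}

\subsection{Proof of Theorem~\ref{thm:integers}}
For $a\ge1$, put $L_a=a\log g_1$, $b=\lfloor L_a/\log g_2\rfloor$ and $t_a=-g_2^b/g_1^a$. These dilations lie in $U=[-1,-1/g_2]$. The case $k_1=k_2=1$ of Hypothesis~H and the Erd\H os--Tur\'an inequality show that the numbers $\log|t_a|$ with $a\le X$ are equidistributed in $[-\log g_2,0]$, with discrepancy $O(X^{-c_0})$ for some $c_0>0$. Apply Lemma~\ref{lem:cover} with $\eps=\min\{1/2,\,c_0/(6C_0)\}$ and with $C\ge\max\{2C_0,g_2\}$. Then take $\theta$ and $\delta$ from Theorem~\ref{thm:master}.

Let $L_0$ be a large constant. Suppose that $a\le X$, and that $t_a$ fails to be $(C,\theta)$-good at some depth in $[L_0,L_a]$. The number $r$ of Lemma~\ref{lem:cover} is at least $\theta L_0-1$. Hypothesis~H gives $r\le r/2+C_0\log(X+1)+O(1)$, so $r\le3C_0\log X$ for large $X$. The proportion of such $a$ is therefore
\begin{equation}\label{eq:bad-a}
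\ll_\theta\sum_{\theta L_0-1\le r\le3C_0\log X}e^{\eps r}(e^{-r}+X^{-c_0})\ll_\theta e^{-\theta L_0/2}+o_{X\to\infty}(1).
\end{equation}

Choose $\phi\ge0$ of integral $1$, with $\hat\phi$ smooth and supported in $[-1/4,1/4]$, and put $Z_L(t)=\nu_{(0,L]}*\phi_L(0)$. Since $0\in\CD_1\cap\CD_2$, the ratio $X(g_1,\CD_1)/X(g_2,\CD_2)$ lies in $(1/g_2,1)$ with positive probability. Fatou's lemma then gives $\int_UZ_L(t)\,dt\ge2c_1$ for some $c_1>0$ and all large $L$. By Proposition~\ref{prop:upper}, $Z_L\le e^{o(L)}$. Hence the relatively open set $\{t\in U:Z_{L_0}(t)>c_1\}$ has measure at least $e^{-o(L_0)}$. Comparing with \eqref{eq:bad-a}, we find a set of $a$ of positive lower density for which $Z_{L_0}(t_a)>c_1$ and $t_a$ is good at every depth in $[L_0,L_a]$.

Fix such an $a$. Choose $\chi$ with $\hat\chi$ smooth and supported in $[-3/4,3/4]$, such that the integer translates of $\hat\chi$ add up to $1$. Then $\chi(0)=\hat\chi(0)=1$, and $\chi$ vanishes at the nonzero integers. We apply Theorem~\ref{thm:master} to the differences $Z_{L'}-Z_L$ with $L\le L'\le L+1$, and finally to $\chi-\phi$ at depth $L_a$. This gives
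\[
\nu_{(0,L_a]}*\chi_{L_a}(0)=Z_{L_0}(t_a)+O_\delta(e^{-\delta L_0})\ge c_1/2 .
\]
For $t=t_a$, the value of $\pi$ on a word on $(0,L_a]$ is $(n_1-n_2)/g_1^a$, where $n_i$ is the integer spelled by its digits in base $g_i$. So the left side is $\asymp g_1^{-\gamma a}$ times the number of words with $n_1=n_2$. \qed

\part{Estimates on average}

\section{Slices at a typical depth}\label{sec:typical}

The argument of this section is an entropy version of Kaufman's transversality argument \cite{Ka}. It is applied to the rotating slopes that appear when one zooms into a slice, as in the work of Wu \cite{Wu}; see also Austin \cite{Au}.

Let $S(M)$ be the largest size of a slice of an interval of length $M$, over all admissible $t$. Since $S(M+M')\ll S(M)S(M')$, we have $S(M)=e^{\beta M+o(M)}$ for some $\beta\ge0$. Assume that $\beta>0$, and consider a sequence of random words $a$, lying in slices of intervals of length $M\to\infty$, with $H(a)\ge\beta M-o(M)$.

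Fix $m_0\ge1$. For each word of the sequence, attach to every depth $c$ a non-random label from a fixed finite set. We require only that the label record how many digits of each base have depth in $(c,c+m_0]$. Choose $c$ uniformly in the interval, independently of $a$. For $m=km_0$, define:
\begin{itemize}
\item $W$, the restriction of $a$ to $(c,c+m]$;
\item $\Lambda$, the list of labels at $c,\ c+m_0,\ \dots,\ c+(k-1)m_0$;
\item $\omega$, the point $(c/\log g_1,\,c/\log g_2)\in\T^2$, rounded to precision $e^{-m}$;
\item $W'$, a conditionally independent copy of $W$, given $c$ and the digits of depth at most $c$.
\end{itemize}
We pass to a subsequence along which the joint laws converge for every $k$, and we compute entropies in the limit.

\begin{lem}\label{lem:kaufman}
We have $H(W|\Lambda)\ge(1+\beta)m-o(m)$ as $k\to\infty$.
\end{lem}

\begin{proof}
The bases are multiplicatively independent, so $H(\omega)=2m+O(1)$. The pair $X=(W,\Lambda)$ consists of $k$ terms of a finite-valued stationary process. If $h$ is its entropy rate, then $H(X)=kh+o(k)$. The values of $\omega$ at depths $c$ and $c+jm$ almost determine each other, uniformly in $j$. Considering $n$ consecutive copies of $X$, we find that
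\[
n\big(H(X|\omega)+O(1)\big)\ge nkh-H(\omega).
\]
Letting $n\to\infty$ gives $I(X;\omega)=o(m)$.

By the chain rule, the entropy of $W$ given $c$ and the digits of depth at most $c$ is at least $\beta m-o_{M\to\infty}(1)$. Hence $H(W'|W,\omega,\Lambda)\ge\beta m$, and so
\begin{equation}\label{eq:lower}
H(W,W',\omega|\Lambda)\ge H(W|\Lambda)+2m+\beta m-o(m).
\end{equation}

Read $W$ and $W'$ as points $(x,y)$ and $(x',y')$ of $[0,1]^2$, and put $e^{-r}=\max\{|x-x'|,|y-y'|,e^{-m}\}$. We claim that $\E r=o(m)$. Fix $\eps>0$. Given $c$ and the earlier digits, the word on $(c,c+\eps m]$ has at most $e^{\beta\eps m+o(m)}$ possible values, and its mean entropy is at least $\beta\eps m-o(m)$. So with probability $1-o(1)$ it takes a value of conditional probability at most $e^{-\beta\eps m/2}$. A square of side $O(e^{-\eps m})$ meets the cylinders of $O(1)$ such words. Thus $\mathbb P(r>\eps m)=o(1)$, which proves the claim.

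Since $W$ and $W'$ continue the same digits inside the same slice,
\[
|(x-x')+t_c(y-y')|\ll e^{-m},\qquad\text{where } t_c=t\,g_1^{-\{c/\log g_1\}}g_2^{\{c/\log g_2\}} .
\]
So $(W,W')$ confines $t_c$ to an interval of length $O(e^{r-m})$, and $\omega$ to $O(e^{m+r})$ values. It follows that
\[
H(W,W',\omega|\Lambda)\le2H(W|\Lambda)+m+o(m).
\]
Comparing this with \eqref{eq:lower} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
If $\beta>0$, apply the lemma to uniform words in slices of maximal size. Since $H(W|\Lambda)\le(1+\gamma)m+O(1)$, we get $\beta\le\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:typical}]
If the proposition fails for some $m_0$ and $\eps$, there is a sequence of counterexamples with $H(a)\ge\gamma M-o(M)$. In particular, $\beta=\gamma$. Include in the label at $c$ the set of words on $(c,c+m_0]$ that are more likely for $a$ than for a uniform word. Let $W_1$ and $\Lambda_1$ be the variables for $k=1$. In the limit, the probability that $W_1$ belongs to the set named by $\Lambda_1$ exceeds the corresponding probability for a uniform word by at least $\eps$. So, given $\Lambda_1$, the entropy of $W_1$ falls short of that of a uniform word by some $\eps'>0$. By subadditivity and stationarity,
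\[
H(W|\Lambda)\le(1+\gamma)m-\eps'k+O(1),
\]
contrary to Lemma~\ref{lem:kaufman}.
\end{proof}

\section{Proof of Proposition~\ref{prop:L2}}\label{sec:L2}

We split off a sparse set of digits, following Shmerkin \cite{Sh14}. The function $\hat\nu_{(N,L]}(\xi)$ is a product with one factor for each digit. Since $\gcd(\CD_i-\CD_i)=1$, a factor has modulus at most $e^{-c}$, for some constant $c>0$, unless its argument $\xi g_1^{-n}$ or $t\xi g_2^{-n}$ is w\kern0pt ithin $1/(2g_i+2)$ of an integer. In the latter case we call the digit \emph{resonant}.

Let $e^{N+l/2}\le|\xi|\le\frac34e^L$, and suppose that $q$ of the digits are not resonant. Let $p_n$ be the integer nearest to $\xi g_1^{-n}$. Then $p_{n-1}-g_1p_n$ is always bounded, and it vanishes when the digits $n-1$ and $n$ are both resonant. Also, $p_n$ is bounded at depth $L$. Hence $\xi=k_1+O(e^N)$ with $\|k_1\|_{g_1}\ll q+1$. Similarly, $t\xi=k_2+O(e^N)$ with $\|k_2\|_{g_2}\ll q+1$. Inserting these in \eqref{eq:good}, we find that $q\gg l$.

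Fix an integer $K$ with $(1-1/K)(1+\gamma)>1$. For each residue $r$ modulo $K$, define $\nu^{(r)}$ like $\nu_{(N,L]}$, but with the digits of index $n\equiv r\pmod K$ replaced by $0$. One residue class contains at least $q/K$ non-resonant digits. So, in the above range of $\xi$,
\[
|\hat\nu_{(N,L]}(\xi)|^2\le e^{-c'l}\sum_r|\widehat{\nu^{(r)}}(\xi)|^2
\]
with $c'=c'(C)>0$. By Proposition~\ref{prop:upper}, applied in the bases $g_1^K$ and $g_2^K$, every interval of length $e^{-L}$ has $\nu^{(r)}$-measure at most $e^{-l+o(l)}$. Plancherel's theorem then gives
\[
\int_{|\xi|\le e^L}|\widehat{\nu^{(r)}}(\xi)|^2\,d\xi\le e^{N+o(l)} .
\]
Thus the frequencies $|\xi|\ge e^{N+l/2}$ contribute at most $e^{N-c'l+o(l)}$ to $\|\nu_{(N,L]}*\psi_L\|_2^2$. The others contribute $O(e^{N-l/2})$, because $|\hat\psi(\xi e^{-L})|\le e^{-l/2}$ for them. \qed

\part{Slices at a prescribed depth}\label{part:prescribed}

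Throughout this part we fix $C$ and consider a sequence of depths $L\to\infty$. For each $L$ we are given a number $t$ that is $(C,o(1))$-good at depth $L$, and a random word $a$ in a slice $\{|\pi-s|\le e^{-L}\}$ of $(0,L]$, such that
\begin{equation}\label{eq:extremal}
H(a)\ge\gamma L-o(L).
\end{equation}
For $A_1,A_2\subset(0,L]$, let $Y$ be the list of the digits of $a$ in base $g_i$ whose depth lies in $A_i$, for $i=1,2$. We write $\Delta(A_1,A_2)=\Delta(Y)$.

\begin{prop}\label{prop:recursion}
There is a $C'=C'(C)\ge1$ with the following property. Fix $0<\rho\le1/(2C')$, and let $A_1,A_2\subset(L-\rho L,L]$ be unions of boundedly many intervals. Then there is a union $I$ of boundedly many intervals, with
\[
A_1\cup A_2\subset I\subset(L-C'\rho L,L]\qquad\text{and}\qquad|I|=|A_1|+|A_2|,
\]
such that
\begin{equation}\label{eq:recursion}
(1+\kappa_2)\Delta(A_1,A_2)\le(\kappa_2-\kappa_1)\Delta(A_1,I)+\kappa_1\Delta(I,I)+o(L).
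\end{equation}
\end{prop}

We construct $I$ in \S\ref{sec:visible} and prove \eqref{eq:recursion} in \S\ref{sec:transfer}.

\section{Unwinding the line}\label{sec:visible}

Write $\pi(a)=x+ty$, where $x$ and $y$ are the parts in base $g_1$ and $g_2$. Then $y=(s-x)/t+O(e^{-L})$. The digits in $Y$ form a bounded number $d$ of runs of consecutive indices $n_0<n\le n_1$. To each run we attach a coordinate of $\T^d$:
\[
g_1^{n_0}x\bmod1\quad\text{in base }g_1,\qquad g_2^{n_0}(s-x)/t\bmod1\quad\text{in base }g_2 .
\]
This defines a map $\varphi:\R\to\T^d$ of the form $\varphi(x)=\varphi(0)+x\bxi$. Let $\CB\subset\R^d$ be the closed box centred at $0$ whose half-width in each coordinate is $g_i^{-(n_1-n_0)}$. Then $Y$ determines $\varphi(x)$ up to a bounded multiple of $\CB$. Put
\[
\CB_c=\CB+[-e^{-c},e^{-c}]\,\bxi .
\]
We call a depth $c$ \emph{visible} if $e^{-c}\bxi\notin\Z^d+4\CB$. In this section and the next, implied constants may also depend on $d$, unless we say otherwise.

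\begin{lem}\label{lem:visible}
There is a union $I$ of boundedly many intervals, with the position and the measure required in Proposition~\ref{prop:recursion}, such that every depth in $I$ is visible, apart from those in $O(1)$ intervals of length $O(1)$.
\end{lem}

\begin{proof}
Put $c_0=L-C'\rho L$. We first show that a bounded multiple of $\CB_{c_0}$ covers $\T^d$. By the transference theorem for convex bodies \cite[Ch.~XI]{Ca}, it suffices to rule out a nonzero $\mathbf k\in\Z^d$ that satisfies $|\mathbf k\cdot\bxi|\le e^{c_0}$ and whose coordinates are at most $g_i^{n_1-n_0}/10$ in absolute value.

For such a vector, $\mathbf k\cdot\bxi=k_1-k_2/t$, where $k_i$ collects the runs in base $g_i$. The runs in each base are disjoint, so $(k_1,k_2)\ne(0,0)$ and $|k_1|\le e^L/5$. A nonzero $k_i$ is $\gg e^{L-\rho L}$. If $C'\ge2$, it follows that
\[
|k_1|\gg e^{L-\rho L}\qquad\text{and}\qquad\|k_1\|_{g_1}+\|k_2\|_{g_2}\ll\rho L+d,
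\]
with constants independent of $d$. This contradicts \eqref{eq:good} once $C'$ is large in terms of $C$.

Let $\operatorname{vol}(c)$ be the measure of the image of $\CB_c$ in $\T^d$. Then
\begin{equation}\label{eq:vol}
\operatorname{vol}(c_0)\asymp1,\qquad\operatorname{vol}(L)\asymp e^{-|A_1|-|A_2|},\qquad\operatorname{vol}(c)\ll e^{c'-c}\operatorname{vol}(c')\quad(c\le c').
\end{equation}
The linear span of $\Z^d\cap4\CB_c$ is monotone in $c$. So $[c_0,L]$ splits into at most $d+1$ intervals, on each of which this span is a fixed subspace $V$. Split such an interval in two, according to whether $e^{-c}\bxi$ belongs to the convex set $V+4\CB$.

If it does not, then $c$ is visible, since a lattice point of $e^{-c}\bxi+4\CB$ would lie in $4\CB_c$, and hence in $V$. If it does, then
\[
\CB_c\subset V+5\CB\subset\Z^d+O(1)\CB_{c'}
\]
for every $c'$ in the interval, because $V$ has a basis of lattice points in $4\CB_{c'}$. So $\operatorname{vol}$ changes only by a bounded factor on this part. By \eqref{eq:vol}, the visible parts have total length at least $|A_1|+|A_2|-O(1)$.

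Finally, a depth in $A_1\cup A_2$ is visible unless it is within $O(1)$ of an endpoint, as one sees from the corresponding coordinate. We obtain $I$ by adding visible intervals, and a piece of length $O(1)$ if necessary, to $A_1\cup A_2$ until the required measure is reached.
\end{proof}

\section{Moving the entropy deficit}\label{sec:transfer}

We first extend \eqref{eq:eta} from digits to words, which we read as integers.

\begin{lem}\label{lem:tensor}
Let $b$ be a uniform word in $\CD_i^n$, independent of the pair $(z,\CG)$, where $z\in\Z/g_i^n\Z$. Put $w=b-z\in\Z/g_i^n\Z$. Then
\[
\Delta(w|\CG)\le\kappa_i\,\Delta(b|w,\CG)\qquad\text{and}\qquad\Delta(w|\CG)\le(1-\alpha_i)\,n\log g_i .
\]
\end{lem}

\begin{proof}
Expose the digits starting from the least significant one. Given the lower digits of $b$ and $z$, the carry is known, so \eqref{eq:eta} applies to the next digit. By the chain rule, $\Delta(w|\CG)\le\eta_i\Delta(z|\CG)$. Since $(b,z)\mapsto(b,w)$ is a bijection, we also have $\Delta(z|\CG)=\Delta(w|\CG)+\Delta(b|w,\CG)$. This proves the first inequality. The second one says that $H(w|\CG)\ge H(b)$.
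\end{proof}

\subsection{Two block lengths}
Fix $\eps>0$. Choose integers $m_1\mid m_2\mid\cdots$, with $m_1$ large and with each term large in terms of the previous one, of $d$ and of $\eps$. Cut $(0,L]$ into intervals of length $m_k$, and add up the entropies, given $Y$, of the corresponding pieces of $a$. The sum is non-increasing in $k$ and at most $2L$. So it drops by at most $\eps L$ from some $k\le\lceil2/\eps\rceil$ to $k+1$. Set $m=m_k$ and $M=m_{k+1}$.

We call the intervals of length $M$ \emph{segments}, and those of length $m$ \emph{blocks}. For a given segment, let $P$ be the word formed by all earlier digits of $a$. Let $b_1,\dots,b_J$, where $J=M/m$, be the words on its blocks, and let $b_{j,i}$ be the part of $b_j$ in base $g_i$. The letter $\mathcal E$ will stand for error terms whose sum over all segments and blocks is $O(\eps L)$ for large $L$. We claim that
\begin{gather}
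H(b_1,\dots,b_J|P)\ge\gamma M-\mathcal E,\qquad H(b_j|P,b_{<j})\ge\gamma m-\mathcal E,\label{eq:branch}\\
I(b_j;b_{<j}|Y)\le\mathcal E,\label{eq:plateau}
\end{gather}
and that
\begin{equation}\label{eq:fresh}
\text{\emph{$b_j$ is nearly uniform and independent of $P$}}.
\end{equation}
The last statement means that the total variation distance, averaged over all blocks, can be made as small as we like in terms of $m$ and $\eps$.

Indeed, \eqref{eq:branch} follows from \eqref{eq:extremal} and the chain rule, because Proposition~\ref{prop:upper} provides the matching upper bounds. Relation \eqref{eq:plateau} restates our choice of $k$. The same upper bounds and Markov's inequality show that, for all but a proportion $o_{M\to\infty}(1)$ of the segments and of the values of $P$, the conditional law of $(b_1,\dots,b_J)$ has entropy at least $(\gamma-o(1))M$. Now Proposition~\ref{prop:typical}, with $m_0=2m$, gives \eqref{eq:fresh}.

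\subsection{The position along the line}
For each $c$, choose a maximal subset $\mathcal N_c$ of $\T^d$ no two points of which differ by an element of $\CB_c$. A translate of a bounded multiple of $\CB_c$ contains $O(1)$ points of $\mathcal N_c$.

Consider a segment $(c,c+M]\subset I$. Discarding $O(1)$ segments, we may assume that all depths within $M$ of it are visible, and that it lies either inside or outside each $A_i$. Let $x_0$ be the part of $x$ given by $P$. As functions of $P$, choose $T\in\mathcal N_c$ and $z\in\R$ with
\[
\varphi(x_0)\in T+(x_0-z)\bxi+\CB,\qquad|x_0-z|\le e^{-c}.
\]
Then $u=x-z$ satisfies
\begin{equation}\label{eq:position}
\varphi(x)\in T+u\bxi+\CB,\qquad u\ll e^{-c}.
\end{equation}
For $0\le j\le J$, let $u_j$ be the dyadic interval containing $u$ whose length is closest to $e^{-c-jm}$.

Let $T'$ and $u'$ be defined like $T$ and $u$, but at depth $c+M$. Then $T'$ almost determines $T$. If two outcomes have the same $T$ and $T'$, then by \eqref{eq:position} their values of $u-u'$ differ by some $v\ll e^{-c}$ with $v\bxi\in\Z^d+4\CB$. By visibility, $v\ll e^{-c-M}$. So $T'$ almost determines $(T,u_J)$, and
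\[
H(T')\ge H(T)+H(u_J|T)-O(1).
\]
Moreover, $Y$ almost determines every $T'$, and each $T$ almost determines those of the earlier segments. Telescoping, we get
\begin{equation}\label{eq:telescope}
H(Y)\ge\sum_{\text{segments in }I}H(u_J|T)-O(\eps L).
\end{equation}

\subsection{The entropy of the position}
Let $z_j=(z_{j,1},z_{j,2})$ consist of the digits, in the $j$-th block, of $z$ in base $g_1$ and of $(s-z)/t$ in base $g_2$. We regard $z_j$ and $b_j$ as elements of a product of two cyclic groups, of total order $\asymp e^{2m}$. Put
\[
w_j=b_j-z_j,\qquad\CG_j=(T,z_{<j}).
\]
Up to an additive error $O(1)$ in each cyclic group, $w_j$ consists of the digits of $u$ and of $-u/t$ in the $j$-th block. The same holds for the first $j$ blocks taken together. We record three consequences.
\begin{enumerate}
\item[(i)] $u_j$ and $(u_{j-1},w_j)$ almost determine each other.
\item[(ii)] $(u_{j-1},b_{<j})$ almost determines $z_{<j}$. Hence $(Y,b_{<j})$ almost determines $(w_j,\CG_j)$.
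\item[(iii)] Given $(u_{j-1},z_j)$, the word $b_j$ lies in $O(1)$ slices of its block, since $x+ty$ is constant in the direction $(1,-1/t)$.
\end{enumerate}

\begin{lem}\label{lem:position}
We have $H(u_J|T)\ge M-\sum_j\Delta(w_j|\CG_j)-\mathcal E$.
\end{lem}

\begin{proof}
By the chain rule and (i),
\begin{align*}
H(u_J|T)&\ge\sum_jH(w_j|\CG_j,u_{j-1})-O(J)\\
&=\sum_j\big(2m-\Delta(w_j|\CG_j)-I(w_j;u_{j-1}|\CG_j)\big)-O(J).
\end{align*}
Since $w_j$ is a function of $(z_j,b_j)$,
\[
I(w_j;u_{j-1}|\CG_j)\le I(z_j;u_{j-1}|\CG_j)+I(b_j;u_{j-1}|\CG_j,z_j).
\]
The pair $(P,b_{<j})$ almost determines $(\CG_j,z_j,u_{j-1})$. So, by \eqref{eq:branch}, the second term on the right is at most
\[
H(b_j)-H(b_j|P,b_{<j})+O(1)\le m+\mathcal E .
\]
For the first term, we expand $H(u_J,z_{\le J}|T)$ by the chain rule in the order $u_0,z_1,u_1,z_2,\dots$, and again with all the $z_j$ first. Comparing the two expansions gives
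\[
\sum_jI(z_j;u_{j-1}|\CG_j)=H(u_0|T)+\sum_jH(u_j|T,u_{j-1},z_{\le j})-H(u_J|T,z_{\le J}).
\]
Here $H(u_0|T)=O(1)$. The middle sum is at most $\gamma M+\mathcal E$, by (i), (iii) and Proposition~\ref{prop:upper}. The last entropy is at least $H(b_1,\dots,b_J|P)-O(1)\ge\gamma M-\mathcal E$. So the left side is at most $\mathcal E$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:recursion}}
The variables $z_j$ and $\CG_j$ are functions of $P$. By \eqref{eq:fresh}, we may therefore apply Lemma~\ref{lem:tensor} to $w_j=(w_{j,1},w_{j,2})$, at the cost of an error $\mathcal E$. Here we use that the conditional entropy of a variable with $e^{O(m)}$ values is continuous in total variation, uniformly in the range of the conditioning variable. We start from
\[
\Delta(w_j|\CG_j)\le\Delta(w_{j,2}|\CG_j)+\Delta(w_{j,1}|\CG_j,w_{j,2},b_{j,2}).
\]
If the block lies in $A_i$, the term for base $g_i$ is at most $(1-\alpha_i)m+\mathcal E$. Otherwise we use the first bound of Lemma~\ref{lem:tensor}, then (ii), and then \eqref{eq:plateau}:
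\begin{align*}
\Delta(w_{j,2}|\CG_j)&\le\kappa_2\Delta(b_{j,2}|Y,b_{<j})+\mathcal E\le\kappa_2\Delta(b_{j,2}|Y)+\mathcal E,\\
\Delta(w_{j,1}|\CG_j,w_{j,2},b_{j,2})&\le\kappa_1\Delta(b_{j,1}|Y,b_{<j},b_{j,2})+\mathcal E\\
&\le\kappa_1\Delta(b_{j,1}|Y,b_{j,2})+\mathcal E .
\end{align*}
By subadditivity of entropy,
\begin{align*}
\sum_{\text{blocks in }I\setminus A_2}\Delta(b_{j,2}|Y)&\le\Delta(A_1,I)-\Delta(A_1,A_2),\\
\sum_{\text{blocks in }I\setminus A_1}\Delta(b_{j,1}|Y,b_{j,2})&\le\Delta(I,I)-\Delta(A_1,I).
\end{align*}
We insert these estimates in Lemma~\ref{lem:position} and \eqref{eq:telescope}. Since $|I|=|A_1|+|A_2|$, the result is
\begin{multline*}
H(Y)\ge\alpha_1|A_1|+\alpha_2|A_2|-\kappa_2\big(\Delta(A_1,I)-\Delta(A_1,A_2)\big)\\
-\kappa_1\big(\Delta(I,I)-\Delta(A_1,I)\big)-O(\eps L).
\end{multline*}
On the other hand, $H(Y)=\alpha_1|A_1|+\alpha_2|A_2|-\Delta(A_1,A_2)+O(1)$. As $\eps$ is arbitrary, \eqref{eq:recursion} follows. \qed

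\section{Proof of Proposition~\ref{prop:prescribed}}\label{sec:iterate}

Put $\rho_k=(2C')^{-k}$, and define $p_0=q_0=1$ and
\[
\begin{pmatrix}p_{k+1}\\q_{k+1}\end{pmatrix}
=\frac1{1+\kappa_2}\begin{pmatrix}\kappa_2&\kappa_2\\\kappa_1&\kappa_2\end{pmatrix}
\begin{pmatrix}p_k\\q_k\end{pmatrix}.
\]
We claim that
\begin{equation}\label{eq:induct}
\Delta(A_1,A_2)\le p_k|A_1|+q_k|A_2|+o(L)
\end{equation}
whenever $A_1,A_2\subset(L-\rho_kL,L]$ are unions of boundedly many intervals. This is trivial for $k=0$. To pass from $k$ to $k+1$, apply \eqref{eq:induct} to the two terms on the right of \eqref{eq:recursion}, whose coefficients are non-negative, and use that $|I|=|A_1|+|A_2|$.

The above matrix has spectral radius $(\kappa_2+\sqrt{\kappa_1\kappa_2})/(1+\kappa_2)$, which is less than $1$ precisely because of \eqref{eq:cond}. So we may fix $k\ge1$ with $p_k+q_k<\tau$, and we set $\lambda=\rho_k$. This number depends only on $C$ and $\tau$.

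Suppose that Proposition~\ref{prop:prescribed} fails for this $\lambda$. Then there is a sequence $L\to\infty$, with $t$ being $(C,o(1))$-good at depth $L$, along which some slice has $e^{\gamma L-o(L)}$ elements ending with a word of $\Omega$. Let $a$ be uniform among these elements, so that \eqref{eq:extremal} holds. With $A=(L-\lambda L,L]$, the assumption on $\Omega$ and \eqref{eq:induct} give
\[
\tau\lambda L\le\Delta(A,A)\le(p_k+q_k)\lambda L+o(L).
\]
This contradiction proves the proposition. \qed

\end{document}
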